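\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\uHom}{\operatorname{\underline{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\DM}{\operatorname{\mathbf{DM}}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\sst}{\mathrm{sst}}
\newcommand{\by}{\xrightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

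\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\begin{document}
\title{A Griffiths theorem for higher Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $m>0$, the higher Chow groups $CH_r(X,m)$ of smooth projective complex varieties contain classes which remain of infinite order in Lawson homology and in the higher N\'eron-Severi groups of Ayoub and Barbieri-Viale. This happens for all $r>0$ and in every dimension not excluded by Suslin's conjecture. It follows that the derived functors of unramified cohomology of $\Gm$ are nonzero in arbitrarily large degrees.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety. The group of $r$-cycles on $X$ modulo algebraic equivalence is the term $m=0$ of two sequences of groups:
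\begin{itemize}
\item the Lawson homology groups $L_rH_{2r+m}(X)=\pi_m\sZ_r(X)$, where $\sZ_r(X)$ is the topological group of $r$-cycles \cite{fried,fg};
\item the higher N\'eron-Severi groups $\NS_r(X,m)$, obtained by deriving the functor ``connected components'' on sheaves with transfers \cite{abv} (see Definition \ref{d1}).
\end{itemize}
Bloch's higher Chow groups map to both:
\begin{align}
CH_r(X,m)&\to L_rH_{2r+m}(X),\label{eq1}\\
CH_r(X,m)&\to \NS_r(X,m).\label{eq2}
\end{align}

For $m=0$, Griffiths discovered that a homologically trivial cycle may have an image of infinite order under these maps \cite{grif}. For $m>0$, every element of $CH_r(X,m)$ is homologically trivial up to torsion, for weight reasons. The corresponding question is therefore whether \eqref{eq1} and \eqref{eq2} always have torsion image. They do for $0$-cycles and for divisors, hence for surfaces. The answer in general is no:

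\begin{thm}\label{t0}
Let $r,m\ge 1$ and $d\ge r+m+2$. There exist a smooth projective complex variety $X$ of dimension $d$ and a class $\xi\in CH_r(X,m)$ whose images under \eqref{eq1} and \eqref{eq2} both have infinite order.
\end{thm}

The varieties are explicit. For $r=1$ and $d=m+3$, one takes a suitable smooth projective model of the product of the elliptic curve $y^2=w^3-w$ with the hypersurface
\[y^2=w^3-w+s^6\prod_{i=1}^{m+1}x_i^6(1-x_i)^6,\]
where $s$ is any transcendental number.

The bound on $d$ should be optimal. Indeed, Suslin's conjecture (see \cite{fhw}) predicts that $L_rH_k(X)\to H_k(X)$ is injective for $k\ge d+r-1$, which forces \eqref{eq1} to have torsion image when $d\le r+m+1$. I do not prove this optimality, nor do I obtain examples over number fields.

The groups $\NS_1(X,m)$ also govern the derived functors of unramified cohomology $R^q_\nr$ of Kahn and Sujatha \cite{birat,rqnr}. In \cite{rqnr}, $R^q_\nr\Gm(X)$ is described in classical terms for $q\le 2$ and is expressed through the groups $\NS_1(X,m)$ for $q\ge 3$. This leaves undecided whether the sequence stops. It does not:

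\begin{thm}\label{t1}
Over $\CC$, we have $R^q_\nr(\Gm\otimes\Q)\ne 0$ for every $q\ge 3$. Moreover, for every $q\ge 3$, at least one of $R^q_\nr\Gm$ and $R^{q+1}_\nr\Gm$ is nonzero.
\end{thm}

To my knowledge, both questions were open. Here is the closest earlier work that I know of. The infinite generation of Griffiths groups was used by Hu to obtain infinitely generated Lawson homology groups \cite{hu}, and by Ayoub to show that the slice filtration does not preserve geometric motives \cite{ayoub}; see also \cite{kum} for $R_\nr$. These phenomena originate in ordinary cycles. Alexandrou and Zhou construct higher Chow cycles which are nonzero modulo $l$, but torsion \cite{az}. Finally, many indecomposable higher Chow cycles are known, for instance on $K3$ surfaces \cite{dams}. Indecomposability is not enough here, as the case of surfaces shows.

The proof goes as follows. The class $\xi$ is a family of curves parametrised by the boundary of an algebraic cube, that is, an algebraic $m$-sphere in the Chow variety of $X$. The functor which defines $\NS_1$ computes the weight $0$ part of homology. Hence, if $\xi$ dies in $\NS_1(X,m)\otimes \Q$, it is already homologically trivial on a motive divisible by the Tate object (Proposition \ref{p2}). The same holds if it dies in rational Lawson homology. A holomorphic form of top degree vanishes on such a motive, so its integral over a chain bounding $\xi$ has to be a period (Proposition \ref{p3}). This extends Griffiths' argument for $m=0$. In the example we show that the integral is not a period, because it does not satisfy a Picard-Fuchs equation in $s$. This last device goes back to Manin \cite{manin}, and was applied to higher Chow cycles in \cite{dams}.

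\section{The period computation}\label{s1}

Fix $m\ge 1$. In this section, $n=m+1$ and $d=n+2$. For $\tau\in\CC$, let $E_\tau$ be the projective cubic
\[y^2=w^3-w+\tau^6,\]
and let $\eta_\tau=dw/y$. This cubic is smooth if $27\tau^{12}\ne 4$. Put $E=E_0$ and
\[t(x)=\prod_{i=1}^n x_i(1-x_i),\qquad \Sigma=\{x\in\A^n\mid t(x)=0\}.\]
Thus $\Sigma$ contains the boundary of the real cube $I^n=[0,1]^n$.

For $s\in\CC^*$, let $V_s$ be the total space of the family of surfaces $E\times E_{st(x)}$ over the open subset $\{27(st(x))^{12}\neq 4\}$ of $\A^n$. It is smooth, irreducible and quasi-projective, of dimension $d$. It carries the regular $d$-form
\[\omega_s=dx_1\wedge\dots\wedge dx_n\wedge\eta_0\wedge\eta_{st(x)}.\]
Over $\Sigma$ the family is constant with fibre $E\times E$, so that $V_s$ contains $\Sigma\times\Delta$, where $\Delta\simeq E$ is the diagonal.

\begin{lemma}\label{l1}
The form $\omega_s$ extends to a holomorphic form on any smooth compactification of $V_s$.
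\end{lemma}

\begin{proof}
It suffices to show that $\omega_s$ is square integrable. Writing $\mu$ for Lebesgue measure, this means that $\int_{\CC^n}A(st(x))\,d\mu(x)<\infty$, where
\[A(\tau)=\int_\CC\frac{d\mu(w)}{|w^3-w+\tau^6|}.\]
The function $A$ is continuous, except for logarithmic singularities at the twelve points where $E_\tau$ is nodal. The substitution $w=\tau^2w'$ shows that $A(\tau)=O(|\tau|^{-2})$ at infinity. In particular $A\in L^{3/2}\cap L^3$, so that
\[h(c)=\int_\CC\frac{A(v)}{|c-4v|}\,d\mu(v)\]
is bounded by H\"older's inequality. For $|c|$ large, cutting the domain of integration at $|v|=|c|/8$ and $|v|=|c|$ gives $h(c)=O(|c|^{-1}\log|c|)$. Hence $h(c)\le C|c|^{-1/2}$ for all $c\ne0$, for some constant $C$. The substitution $v=cx_1(1-x_1)$ now yields
\[\int_\CC A(cx_1(1-x_1))\,d\mu(x_1)=\frac{2h(c)}{|c|}\le 2C|c|^{-3/2}.\]
Take $c=s\prod_{i\ge2}x_i(1-x_i)$. Since $|x(1-x)|^{-3/2}$ is integrable on $\CC$, we are done.
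\end{proof}

Choose $\epsilon>0$ such that $E_\tau$ is smooth for $|\tau|<\epsilon$, and a $C^\infty$ trivialisation $\psi_\tau:E\to E_\tau$ over this disc with $\psi_0=1_E$. For $0<|s|<\epsilon$, the map
\[I^n\times E\to V_s,\qquad (x,z)\mapsto (x,z,\psi_{st(x)}(z))\]
defines a $d$-chain $\Gamma_s$ with boundary $\partial I^n\times\Delta$. Put $\nu(s)=\int_{\Gamma_s}\omega_s$.

\begin{lemma}\label{l2}
The function $\nu$ extends holomorphically to the disc $|s|<\epsilon$, and is not identically $0$.
\end{lemma}

\begin{proof}
We have $\nu(s)=\int_{I^n}\phi(st(x))\,dx$, where $\phi(\tau)=\int_E\eta_0\wedge\psi_\tau^*\eta_\tau$. The function $\phi$ is a constant linear combination of the periods of $\eta_\tau$, hence is holomorphic: say $\phi(\tau)=\sum\phi_a\tau^a$. If $\phi(\tau)=0$, the class of $\psi_\tau^*\eta_\tau$ is proportional to that of $\eta_0$, so $E_\tau\simeq E$. As $j(E_\tau)$ is not constant, $\phi\ne0$. Finally,
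\[\nu(s)=\sum_{a\ge0}\phi_a\Big(\int_0^1x^a(1-x)^a\,dx\Big)^ns^a,\]
and the integrals are positive.
\end{proof}

Let $F=\CC(\tau,w,y)$ be the function field of the surface $y^2=w^3-w+\tau^6$. We embed it by $\tau\mapsto st(x)$ in the function field $F'=\CC(s,x,w,y)$ of the hypersurface $y^2=w^3-w+(st(x))^6$. Partial derivatives are taken with respect to the coordinates $(\tau,w)$ on $F$ and $(s,x,w)$ on $F'$.

\begin{prop}\label{p1}
There is a differential operator $\Lambda\in\CC[s,s^{-1}]\langle\partial_s\rangle$ such that\\
a) $\Lambda(1/y)\in\partial_wF'+\sum_i\partial_{x_i}F'$;\\
b) $\Lambda f\ne0$ for any nonzero $f\in\CC[[s]]$.
\end{prop}

\begin{proof}
Write $\partial=\partial_\tau$ and $\theta=\tau\partial$. Let $\mathcal{O}$ be the local ring of $\CC[\tau]$ at $0$. Since $E_0$ is smooth, the Gauss-Manin connection has no pole at $0$: the $\mathcal{O}$-submodule of $F/\partial_wF$ spanned by $1/y$ and $w/y$ is stable under $\partial$. It is Noetherian, so some $\partial^e(1/y)$ is an $\mathcal{O}$-linear combination of the lower derivatives of $1/y$ in $F/\partial_w F$. Clearing denominators, we get
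\[L=\sum_{j=0}^eq_j(\tau)\partial^j,\qquad q_j\in\CC[\tau],\quad q_e(0)=1,\]
with $L(1/y)\in\partial_wF$. Any left multiple of $L$ in $\CC[\tau]\langle\partial\rangle$ has this last property.

Grade $\CC[\tau]\langle\partial\rangle$ by $\deg\partial=1$ and $\deg\tau=-1$. For $k\ge0$, the part of degree $k$ is $\CC[\theta]\partial^k$. The component of highest degree of $L$ is $\partial^e$. Hence, for $K$ large,
\[\partial^{K-e}L\in\partial^K+\sum_{0\le k<K}\CC[\theta]\partial^k.\]
Let $D=\tau^{-1}\theta^n=(\theta+1)^{n-1}\partial$, so that
\[D^k=\big((\theta+1)\cdots(\theta+k)\big)^{n-1}\partial^k.\]
Multiplying $\partial^{K-e}L$ on the left by $((\theta+1)\cdots(\theta+K))^{n-1}$, we find polynomials $p_k$ such that
\begin{equation}\label{eq3}
\Big(D^K+\sum_{0\le k<K}p_k(\theta)D^k\Big)(1/y)\in\partial_wF.
\end{equation}

Write $\equiv$ for congruence modulo $\partial_wF'+\sum_i\partial_{x_i}F'$; this subspace is stable under $\CC[s,s^{-1}]\langle\partial_s\rangle$. Let $g\in F$. With $\theta_s=s\partial_s$ and $u_i=x_i(1-x_i)$, we have $\theta_sg=\theta g$ and
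\[\partial_{x_i}\big((2x_i-1)g\big)=2g-\frac{1-4u_i}{u_i}\,\theta g=(4\theta+2)g-u_i^{-1}\theta g.\]
Therefore $f\cdot(4\theta+2)g\equiv f\cdot u_i^{-1}\theta g$ for any rational function $f$ of the $x_j$, $j\ne i$. Using this for $i=1,\dots,n$ in turn, we get
\[(4\theta+2)^ng\equiv(u_1\cdots u_n)^{-1}\theta^ng=sDg.\]
In other words, $Dg\equiv\Theta g$ with $\Theta=s^{-1}(4\theta_s+2)^n$. By \eqref{eq3}, a) holds for
\[\Lambda=\Theta^K+\sum_{0\le k<K}p_k(\theta_s)\Theta^k.\]
If $f=s^a+(\text{higher terms})$, the coefficient of $s^{a-K}$ in $\Lambda f$ is
\[\prod_{j=0}^{K-1}\big(4(a-j)+2\big)^n.\]
It is nonzero because $a$ is an integer, which proves b).
\end{proof}

By a \emph{period} of a closed $d$-form on a variety $U$, we mean its integral over a class in $H_d(U,\Q)$.

\begin{cor}\label{c1}
There exist a transcendental number $s$ with $|s|<\epsilon$ and a dense Zariski open subset $U\subset V_s$ such that $\int_{\Gamma_s}\omega_s$ is not a period of $\omega_s$ on $U$.
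\end{cor}

\begin{proof}
Write $\Lambda(1/y)=\partial_wG_0+\sum_i\partial_{x_i}G_i$. In the total space of the family $(V_s)$, choose a dense Zariski open subset $\sU$ on which $w$, $y$, $1/y$ and the $G_i$ are regular. There is a dense Zariski open subset of the $s$-line over which $\sU$ is a locally trivial topological fibration with nonempty fibres $\sU_s$ \cite{verdier}. Let $B$ be a disc contained in this subset and in $\{0<|s|<\epsilon\}$.

Over $B$, the countable group $H_d(\sU_s,\Q)$ is constant. Each of its elements $c$ defines a holomorphic function $\nu_c(s)=\int_c\omega_s$ on $B$, and $\Lambda\nu_c=0$ by Stokes' theorem. On the other hand, $\Lambda\nu\ne0$ by Lemma \ref{l2} and Proposition \ref{p1} b). So each $\nu-\nu_c$ has at most countably many zeroes in $B$. Take $s\in B$ transcendental and outside all these zeroes, and $U=\sU_s$.
\end{proof}

\section{Higher N\'eron-Severi groups}\label{s2}

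Let $\DM^\eff$ be Voevodsky's category of (unbounded) effective motivic complexes over $\CC$ \cite{voe}, and $\DM^\eff_\Q$ its version with rational coefficients. We view them as stable $\infty$-categories. Their compact objects are the \emph{geometric} motives; these form the thick subcategory generated by the motives of smooth projective varieties, and include the motive $M(T)$ of any variety $T$. Every object is a filtered colimit of geometric motives.

For a complex of abelian groups $C$, viewed as a complex of constant sheaves, and a smooth connected variety $U$, we have $\Hom(M(U),C[i])=H^i(C)$. Hence the functor $D(\mathrm{Ab})\to\DM^\eff$ commutes with sums and products. It therefore has a left adjoint
\[L\pi_0:\DM^\eff\to D(\mathrm{Ab}),\]
and $L\pi_0M(U)=\Z$.

If $X$ is smooth projective, put $P_r(X)=\uHom(\Z(r)[2r],M(X))\in\DM^\eff$. Then
\[CH_r(X,m)=\Hom(\Z(r)[2r+m],M(X))=\Hom(\Z[m],P_r(X)).\]

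\begin{defn}[cf. \cite{abv,rqnr}]\label{d1}
We set $\NS_r(X,m)=H_m(L\pi_0P_r(X))$. The map \eqref{eq2} is obtained by applying $L\pi_0$ to a morphism $\Z[m]\to P_r(X)$.
\end{defn}

We shall use the Hodge realisation \cite{huber}. It attaches to a geometric motive $N\in \DM^\eff_\Q$ rational mixed Hodge structures $H_i(N)$, with duals $H^i(N)$. It turns exact triangles into long exact sequences, is compatible with Tate twists, and gives back the mixed Hodge structures of \cite{deligne} on varieties and pairs. By d\'evissage to smooth projective varieties, the Hodge types $(p,q)$ which occur in $H^i(N)$ satisfy $p,q\ge0$.

The next lemma is a form of the classical fact that weight $0$ is combinatorial \cite{deligne}.

\begin{lemma}\label{l3}
For $N\in\DM^\eff_\Q$ geometric, the unit $N\to L\pi_0N$ induces isomorphisms $\Gr^W_0H_i(N)\simeq H_i(L\pi_0N)$.
\end{lemma}

\begin{proof}
The complex $L\pi_0N$ is perfect, so it defines a geometric motive whose homology has weight $0$. We thus get a morphism of homological functors of $N$. For $N=M(Y)$ with $Y$ smooth, projective and connected, it is the identity of $\Q$ if $i=0$, and both sides vanish if $i\ne0$. The general case follows.
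\end{proof}

\begin{prop}\label{p2}
A class $\xi\in CH_r(X,m)$ has torsion image in $\NS_r(X,m)$ if and only if it factors in $\DM^\eff_\Q$ as
\begin{equation}\label{eq4}
\Q(r)[2r+m]\by{u(r)[2r]}N(r)[2r]\by{v}M(X),
\end{equation}
where $N$ is an effective geometric motive and $u:\Q[m]\to N$ induces $0$ on homology.
\end{prop}

\begin{proof}
By adjunction, factorisations of the shape \eqref{eq4} correspond to factorisations $\Q[m]\by{u}N\to P_r(X)\otimes\Q$. Write $P_r(X)\otimes\Q$ as a filtered colimit of geometric motives. Since $\Q[m]$ is compact and $L\pi_0$ commutes with colimits, $\xi$ vanishes in $\NS_r(X,m)\otimes\Q$ if and only if there is such a factorisation with $H_m(L\pi_0u)=0$. A morphism of mixed Hodge structures $\Q\to H_m(N)$ is zero if and only if it is zero on $\Gr_0^W$. By Lemma \ref{l3}, the conditions $H_m(L\pi_0u)=0$ and $H_m(u)=0$ are therefore equivalent.
\end{proof}

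\section{Hodge theory}

In this section $X$ is smooth, projective and connected, of dimension $d=m+3$, and $\omega$ is a holomorphic $d$-form on $X$.

\begin{lemma}\label{l4}
If $U\subset X$ is a dense Zariski open subset, $\omega$ has the same periods on $U$ as on $X$.
\end{lemma}

\begin{proof}
The image $H$ of $H_d(U)\to H_d(X)$ is a sub-Hodge structure. By polarisability it has a complement $H'$, which is dual to $\Ker(H^d(X)\to H^d(U))$. This kernel has no part of type $(d,0)$, because global logarithmic forms inject into $H^d(U,\CC)$ \cite{deligne}. Hence $\omega$ vanishes on $H'$.
\end{proof}

\begin{prop}\label{p3}
Let $f:Z\to X$ be a morphism from a variety of dimension $<d$. Let $\zeta:\Z(1)[d-1]\to M(Z)$, and $\xi=f_*\zeta\in CH_1(X,m)$. Let $\Gamma$ be a $d$-chain on $X$ with $\partial\Gamma=f_*\gamma$, where $\gamma$ is a cycle on $Z$ whose class lies in the image of $H_{d-1}(\zeta)$.

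If $\xi$ has torsion image in $\NS_1(X,m)$, then $\int_\Gamma\omega$ is a period of $\omega$ on $X$.
\end{prop}

\begin{proof}
Factor $\xi$ as in \eqref{eq4}, with $r=1$. Let $C'$, $C$ and $M(X,Z)$ be the cones of $u(1)[2]$, $\xi$ and $f$. We have morphisms of exact triangles
\[\begin{array}{ccccc}
\Q(1)[d-1]&\longrightarrow&N(1)[2]&\longrightarrow&C'\\
\|&&\big\downarrow{\scriptstyle v}&&\big\downarrow{\scriptstyle a}\\
\Q(1)[d-1]&\longrightarrow&M(X)&\longrightarrow&C\\
\big\downarrow{\scriptstyle\zeta}&&\|&&\big\downarrow{\scriptstyle b}\\
M(Z)&\longrightarrow&M(X)&\longrightarrow&M(X,Z).
\end{array}\]

Write $[\gamma]=\zeta_*e$ with $e\in H_{d-1}(\Q(1)[d-1])$. Since $u$ is zero on homology, $e$ is the boundary of some $e'\in H_d(C')$. Then $(ba)_*e'$ and the class $[\Gamma]\in H_d(X,Z)$ of $(\Gamma,\gamma)$ have the same boundary in $H_{d-1}(Z)$. So
\[[\Gamma]=(ba)_*e'+c\]
for some $c$ coming from $H_d(X)$.

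As $\dim Z<d$, the form $\omega$ defines a class $\tilde\omega\in F^dH^d(X,Z)_\CC$, whose value on $[\Gamma]$ is $\int_\Gamma\omega$. It remains to show that $(ba)^*\tilde\omega=0$. Consider the exact sequence of mixed Hodge structures
\[\Q(-1)\to H^d(C')\to H^{d-2}(N)(-1).\]
The image of $(ba)^*\tilde\omega$ in the last term is $v^*[\omega]$. The image of $v^*$ is a pure sub-Hodge structure of $H^{d-2}(N)(-1)$, so its Hodge types satisfy $p,q\ge1$. Since $[\omega]$ has type $(d,0)$, we get $v^*[\omega]=0$. Thus $(ba)^*\tilde\omega$ lies in $F^d$ of a quotient of $\Q(-1)$, which is $0$ because $d\ge2$.
\end{proof}

\section{Back to Section \ref{s1}}\label{s4}

Triangulate the $m$-sphere $\partial I^n$ by affine simplices, each contained in a face of the cube. Each of them extends to an affine map from the algebraic $m$-simplex to $\Sigma$. The fundamental cycle thus becomes a cycle of the Suslin complex of $\Sigma$, that is, a morphism
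\[\sigma:\Z[m]\to M(\Sigma),\]
whose homology class is $[\partial I^n]$.

Recall that if $X$ is projective and $T$ is any variety, a family of $r$-cycles on $X$ parametrised by $T$ (an equidimensional relative cycle) defines a morphism $M(T)(r)[2r]\to M(X)$. This construction is additive in the family and natural in $T$ \cite{fv}, \cite[\S 4.2]{voe}. For $T=\Sigma$, composition with $\sigma$ gives an element of $CH_r(X,m)$, which we call the \emph{class of the family}.

\begin{thm}\label{t2}
Let $s$ be transcendental, and let $X$ be a smooth projective compactification of $V_s$. The class $\xi\in CH_1(X,m)$ of the family of curves $(\{x\}\times\Delta)_{x\in\Sigma}$ has an image of infinite order in $\NS_1(X,m)$.
\end{thm}

\begin{proof}
The statement is invariant under automorphisms of $\CC$, so we may assume that $s$ is the number given by Corollary \ref{c1}. Let $Z=\Sigma\times\Delta$, and let
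\[\zeta:\Z(1)[m+2]\to M(\Sigma)\otimes M(\Delta)=M(Z)\]
be the product of $\sigma$ and the fundamental class $\Z(1)[2]\to M(\Delta)$. Then $\xi$ is the image of $\zeta$, and the image of $H_{m+2}(\zeta)$ is spanned by the class of $\partial I^n\times\Delta=\partial\Gamma_s$.

By Lemma \ref{l1}, $\omega_s$ is holomorphic on $X$. If $\xi$ had torsion image, $\int_{\Gamma_s}\omega_s$ would be a period of $\omega_s$ on $X$ by Proposition \ref{p3}, hence on $U$ by Lemma \ref{l4}. This contradicts Corollary \ref{c1}.
\end{proof}

\section{Proof of Theorem \ref{t0}}

Let $\sC_r(X)$ be the Chow monoid of effective $r$-cycles on a smooth projective variety $X$. It is a disjoint union of projective varieties, which we take seminormal. We use the following standard facts.
\begin{enumerate}
\item Each component of $\sC_r(X)$ carries a family of $r$-cycles, and any family of effective $r$-cycles parametrised by a seminormal variety is pulled back from these \cite{fried,sv}.
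\item The group $\sZ_r(X)$ is a homotopy-theoretic group completion of $\sC_r(X)$ \cite{fg}. So its homology is obtained from that of $\sC_r(X)$ by inverting the translations by effective cycles \cite{mds}.
\item The map \eqref{eq1} is obtained by restricting families of cycles over algebraic simplices to the real simplices \cite{fg,fhw}.
\end{enumerate}

\begin{prop}\label{p4}
Let $\xi\in CH_r(X,m)$ be the class of a family of effective $r$-cycles parametrised by $\Sigma$. If $\xi$ has torsion image in $L_rH_{2r+m}(X)$, it has torsion image in $\NS_r(X,m)$.
\end{prop}

\begin{proof}
The normal crossing divisor $\Sigma$ is seminormal and connected. By (1), the family is given by a morphism $g:\Sigma\to\sC_r(X)$. By (3), the image of $\xi$ in $\pi_m\sZ_r(X)$ is the class of the sphere $g_{|\partial I^n}$, translated to the origin. If it is torsion, $g_*[\partial I^n]$ vanishes in $H_m(\sZ_r(X),\Q)$. By (2), there is then an effective cycle $z$ such that $g'=g+z$ sends $[\partial I^n]$ to $0$ in $H_m(T,\Q)$, where $T$ is the connected component of $\sC_r(X)$ containing $g'(\Sigma)$.

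The class of the constant family $z$ is $0$, because $\Hom(\Z[m],\Z)=0$. So $\xi$ is also the class of the family given by $g'$. It therefore factors as in \eqref{eq4}, with $N=M(T)$, $u=g'_*\sigma$, and $v$ given by the universal family. We conclude by Proposition \ref{p2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0}]
Let $(X_0,\xi_0)$ be as in Theorem \ref{t2}, and let $e=d-m-3$, so that $e\ge r-1$. Put $X=X_0\times\PP^e$, and let $\xi$ be the class of the family $(\{x\}\times\Delta\times\PP^{r-1})_{x\in\Sigma}$. The projection of $M(X)$ onto its summand $M(X_0)(r-1)[2r-2]$ induces, by the cancellation theorem \cite{voecan}, a morphism $P_r(X)\to P_1(X_0)$ which carries $\xi$ to $\xi_0$. By Theorem \ref{t2}, $\xi$ has infinite order in $\NS_r(X,m)$. By Proposition \ref{p4}, it also has infinite order in $L_rH_{2r+m}(X)$.
\end{proof}

\section{The derived functors of unramified cohomology}

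For $X$ smooth projective, the first step of the slice filtration \cite{hk} is an exact triangle
\begin{equation}\label{eq5}
P_1(X)(1)[2]\to M(X)\to\nu_{\le0}M(X)\by{+1}
\end{equation}
where $\nu_{\le0}M(X)$ is the birational motive of $X$. The functor $R_\nr$ is right adjoint to the inclusion of birational motives into $\DM^\eff$. For a homotopy invariant Nisnevich sheaf with transfers $\sF$, one has \cite{birat,rqnr}
\[R^q_\nr\sF(X)=\Hom(\nu_{\le0}M(X),\sF[q]).\]

\begin{proof}[Proof of Theorem \ref{t1}]
We first recall the computation of \cite{rqnr}. Let $R=\Z$ or $\Q$, and $\sF=\Gm\otimes R\simeq R(1)[1]$. The Nisnevich cohomology of $\sF$ on $X$ vanishes in degrees $\ge2$. For $q\ge3$, \eqref{eq5} and cancellation therefore give
\[R^q_\nr\sF(X)\simeq\Hom(P_1(X),R[q-2])\simeq\Hom(L\pi_0P_1(X),R[q-2]),\]
hence an exact sequence
\begin{multline*}
0\to\Ext(\NS_1(X,q-3),R)\to R^q_\nr\sF(X)\\
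\to\Hom(\NS_1(X,q-2),R)\to0.
\end{multline*}

Now take $X$ as in Theorem \ref{t2}, with $m=q-2$. Then $\NS_1(X,q-2)$ is not torsion, which settles the case $R=\Q$. If $R^q_\nr\Gm(X)$ and $R^{q+1}_\nr\Gm(X)$ were both $0$, the group $G=\NS_1(X,q-2)$ would satisfy $\Hom(G,\Z)=\Ext(G,\Z)=0$. Such an abelian group is $0$ \cite{nunke}, a contradiction.
\end{proof}

Ayoub's example \cite{ayoub} shows that the slices of a pure motive need not be of finite type. They need not be pure either:

\begin{cor}\label{c2}
For any $m\ge1$, there is a smooth projective complex variety $X$ of dimension $m+3$ such that $\Q(1)[m+2]$ is a direct summand of the slice $\nu_1M(X)\otimes\Q$.
\end{cor}

\begin{proof}
Take $(X,\xi)$ as in Theorem \ref{t2}. A linear form $\NS_1(X,m)\to\Q$ with value $1$ on $\xi$ defines a morphism $P_1(X)\to L\pi_0P_1(X)\to\Q[m]$, which is rationally a retraction of $\xi$. It remains to note that $\nu_1M(X)=(\nu_{\le0}P_1(X))(1)[2]$ and $\nu_{\le0}\Q=\Q$.
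\end{proof}

\begin{thebibliography}{99}
\bibitem{az} T. Alexandrou, L. Zhou, \emph{Torsion higher Chow cycles modulo $\ell$}, arXiv:2503.20004.
\bibitem{dams} P. L. del Angel, S. M\"uller-Stach, \emph{The transcendental part of the regulator map for $K_1$ on a mirror family of $K3$-surfaces}, Duke Math. J. \textbf{112} (2002).
\bibitem{ayoub} J. Ayoub, appendix to A. Huber, \emph{Slice filtration on motives and the Hodge conjecture}, Math. Nachr. \textbf{281} (2008).
\bibitem{abv} J. Ayoub, L. Barbieri-Viale, \emph{$1$-motivic sheaves and the Albanese functor}, J. Pure Appl. Algebra \textbf{213} (2009).
\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971), \textbf{44} (1974).
\bibitem{fried} E. Friedlander, \emph{Algebraic cycles, Chow varieties, and Lawson homology}, Compositio Math. \textbf{77} (1991).
\bibitem{fg} E. Friedlander, O. Gabber, \emph{Cycle spaces and intersection theory}, in Topological methods in modern mathematics, Publish or Perish, 1993.
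\bibitem{fhw} E. Friedlander, C. Haesemeyer, M. Walker, \emph{Techniques, computations, and conjectures for semi-topological $K$-theory}, Math. Ann. \textbf{330} (2004).
\bibitem{fv} E. Friedlander, V. Voevodsky, \emph{Bivariant cycle cohomology}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Studies \textbf{143}, 2000.
\bibitem{grif} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. \textbf{90} (1969).
\bibitem{hu} W. Hu, \emph{Infinitely generated Lawson homology groups on some rational projective varieties}, Proc. Amer. Math. Soc. \textbf{137} (2009).
\bibitem{huber} A. Huber, \emph{Realization of Voevodsky's motives}, J. Algebraic Geom. \textbf{9} (2000); corrigendum, \textbf{13} (2004).
\bibitem{hk} A. Huber, B. Kahn, \emph{The slice filtration and mixed Tate motives}, Compos. Math. \textbf{142} (2006).
\bibitem{birat} B. Kahn, R. Sujatha, \emph{Birational motives, II: triangulated birational motives}, Int. Math. Res. Not. (2017).
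\bibitem{rqnr} B. Kahn, R. Sujatha, \emph{The derived functors of unramified cohomology}, Selecta Math. \textbf{24} (2018).
\bibitem{kum} D. Kumallagov, \emph{A coproduct obstruction for derived unramified cohomology}, arXiv:2606.15451.
\bibitem{manin} Yu. Manin, \emph{Rational points of algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963).
\bibitem{mds} D. McDuff, G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. \textbf{31} (1976).
\bibitem{nunke} R. Nunke, \emph{Modules of extensions over Dedekind rings}, Illinois J. Math. \textbf{3} (1959).
\bibitem{sv} A. Suslin, V. Voevodsky, \emph{Relative cycles and Chow sheaves}, in Ann. of Math. Studies \textbf{143}, 2000.
\bibitem{verdier} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini-Sard}, Invent. Math. \textbf{36} (1976).
\bibitem{voe} V. Voevodsky, \emph{Triangulated categories of motives over a field}, in Ann. of Math. Studies \textbf{143}, 2000.
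\bibitem{voecan} V. Voevodsky, \emph{Cancellation theorem}, Doc. Math., Extra Volume Suslin (2010).
\end{thebibliography}

\end{document}
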